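# Arnold diffusion for generic perturbations of any integrable Hamiltonian with three degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hamiltonians $h(I)+\varepsilon f(\theta,I)$ with three degrees of freedom, where $h$ is real-analytic and otherwise arbitrary. We prove that for almost every real-analytic $f$, in the sense of prevalence, and for every sufficiently small $\varepsilon>0$, there is a solution whose actions drift by an amount independent of $\varepsilon$. This includes $h(I)=\alpha\cdot I$ for every non-resonant vector $\alpha$, Diophantine or not, and answers two questions of Bounemoura in three degrees of freedom. Unless $h$ is a function of one non-resonant linear form, the set of such perturbations is also residual.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and let $B\subset\mathbb R^n$ be bounded, open and convex. Consider
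$$H(\theta,I)=h(I)+\varepsilon f(\theta,I),\qquad(\theta,I)\in\mathbb T^n\times B.$$
Under non-degeneracy assumptions on $h$, the KAM theorem confines the actions of most solutions forever, and the Nekhoroshev theorem confines those of all solutions for a very long time. Arnold [Arn64] gave an example in which some actions nevertheless move by an amount independent of $\varepsilon$. He conjectured that this is typical when $n\ge3$.

For strictly convex $h$ and finitely differentiable $f$, versions of the conjecture were announced by Mather and proved in [BKZ16, Che18, CX15, KZ20]. Analytic perturbations of systems that already have a hyperbolic part were treated in [GT17, CL22]. A recent preprint of Gulkanov [Gul26] treats analytic systems in any dimension without convexity. For $h$ in an open dense class, a residual set of $f$ and all small $\varepsilon$, it connects neighborhoods of any two tori on a component of a level set of $h$. All these results on the conjecture need the level sets of $h$ to be curved. In particular they exclude harmonic oscillators.

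Bounemoura [Bou15] studied the linear case $h(I)=\alpha\cdot I$. For resonant $\alpha$, he showed that a generic perturbation creates a fast drift. For non-resonant $\alpha$, he showed that a generic perturbation has many invariant tori and is stable for a doubly exponentially long time. He left two questions open.

**Question 1.** If $\alpha$ is non-resonant, does a generic perturbation of $\alpha\cdot I$ have unstable solutions?

**Question 2.** If $n\ge3$ and $h$ is arbitrary, does a generic perturbation of $h$ have unstable solutions?

We answer both positively for $n=3$, in the analytic category and for all small $\varepsilon$.

The main difficulty lies in the linear case. The resonances that meet the domain then depend on $\varepsilon$, and their orders tend to infinity. No finite set of conditions on $f$ controls them, and a segment of fixed length on one of them may be crossed by an unbounded number of others of almost the same order. We select a resonance by an argument from the geometry of numbers. We then show, with a normal form that loses almost no analyticity, that its amplitude almost surely dominates all those that cross it.

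Along such a resonance there is a normally hyperbolic cylinder, and the obstruction to drift is an invariant circle that homoclinic excursions cannot cross. An analytic perturbation cannot change the excursions without also moving the circles. We therefore derive from the obstruction a finite-dimensional condition that does not involve the circle. It comes from orbits that follow two separatrix loops in succession, with all four choices of upper and lower loops.

Several ideas come from earlier work. Invariant circles as the obstruction appear in [Moe02, LeC07], and the variational arguments follow Mather, [CY04] and [Ber08]. Scattering maps are combined with recurrence in [GLS20]. Multiple homoclinic loops are used for analytic systems in [GT17] and [Gul26]. The latter also uses two independent degeneracies to handle every value of $\varepsilon$. Our normal form is a variant of Koch's elimination of non-resonant modes [Koc99].

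## 2. Main results

From now on $n=3$, and $|\cdot|$ is the Euclidean norm. Fix $s,r>0$. Let $\mathcal A$ be the separable Banach space of real functions $f=\sum_kf_k(I)e^{ik\cdot\theta}$ whose coefficients are holomorphic on the complex $r$-neighborhood of $B$ and continuous on its closure, with norm
$$\|f\|=\sum_{k\in\mathbb Z^3}e^{s|k|}\sup|f_k|.$$

A Borel set is *shy* if all its translates are null for some compactly supported probability measure. Its complement is then *prevalent*. Countable unions of shy sets are shy, and prevalent sets are dense [HSY92].

We call $f$ *diffusive for $h$* if for every ball $B'\subset B$ there are $\delta_0,\varepsilon_0>0$ with the following property. For every $0<\varepsilon\le\varepsilon_0$, the system $h+\varepsilon f$ has a solution in $\mathbb T^3\times B'$ such that
$$|I(\tau)-I(0)|>\delta_0\quad\text{for some }\tau.$$
This is a Borel condition on $f$.

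**Theorem 1.** *For every real-analytic $h:B\to\mathbb R$, the set of perturbations that are diffusive for $h$ is prevalent in $\mathcal A$.*

The hardest case is the following one, which contains Question 1.

**Theorem 2.** *Let $\alpha\in\mathbb R^3$ be non-resonant, and let $h$ be a non-constant real-analytic function of $\alpha\cdot I$. Then the set of perturbations that are diffusive for $h$ is prevalent in $\mathcal A$.*

No arithmetic condition is imposed on $\alpha$. Where the stability theorem of [Bou15] applies, the drift takes at least a doubly exponential time.

**Theorem 3.** *If $h$ is not as in Theorem 2, the set of perturbations that are diffusive for $h$ is also residual in $\mathcal A$.*

As in the resonant case of [Bou15], the drift $\delta_0$ depends on $f$ but not on $\varepsilon$. We do not prescribe the path of the actions, and we do not know whether the set in Theorem 2 is residual. We prove nothing for $n\ge4$: Lemma 8 below uses both the dimension and the strict convexity of the Euclidean norm.

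## 3. Resonant channels

### 3.1. Definition and statement

A *model* is a smooth function $\frac12\hat A(P)Y^2+\hat V(x,P)$ on $\mathbb T\times\mathbb R\times[-2,2]$ with three properties:

- $\hat A>0$;
- $\hat V(\cdot,P)$ has a unique maximum, which is non-degenerate and located at $x=0$;
- $\partial_P^2\hat V(0,P)\ne0$.

Fix a compact family $\mathcal M$ of models, and $Y_0$ such that their separatrices lie in $|Y|\le Y_0/2$.

Let $(x,\varphi,t)$ be linear coordinates on the universal cover of $\mathbb T^3$, with conjugate actions $(y,p,e)$. We require that $x=k\cdot\theta$ for a primitive vector $k$, and that the torus $\{x=0\}$ be $\mathbb R/L\mathbb Z\times\mathbb R/T\mathbb Z$. No bounds on $L$ or $T$ are assumed.

**Definition.** An *$\eta$-channel* is a part of an energy level which, after a symplectic or anti-symplectic change of variables, has the equation $e+\mathcal H_0+\mathcal R=0$ for $p$ near an interval $[p_-,p_+]$, where
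$$\mathcal H_0=g(p)+\tfrac12A(p)(y-y_*(p))^2+V(x,p),\qquad V(0,p)=0.$$
The function $V(\cdot,p)$ has its maximum at $0$. Moreover, for each $p_0\in[p_-,p_+]$ there must be a chart
$$y=y_0+\beta(p-p_0)+\mu Y,\qquad p=p_0+\ell P,\qquad\phi=\varphi+\beta x-\omega t,$$
and a rate $\nu>0$, with $0<\mu\le\ell\le(p_+-p_-)/100$, such that:

1. On $|Y|\le Y_0$, $|P|\le2$, the function $(\mathcal H_0-\omega p)/\mu\nu$ is $\eta$-close to a model up to a constant, and $\mathcal R/\mu\nu$ is $\eta$-small. Both bounds are in the $C^{20}$ norm in $(x,\phi,Y,P)$, uniformly in $t$.
2. The numbers $\mu,\ell,\nu$ change by a factor at most 2 when $p_0$ moves by $\ell$.

With $t$ as time, the flow on the channel is that of $\mathcal H=\mathcal H_0+\mathcal R$.

Two normalizations will be used without comment. The sign of $\mathcal H$ can be changed by $(x,\varphi,e)\mapsto(-x,-\varphi,-e)$. A maximum located at $x_*(p)$ is moved to $0$ by the symplectic map $(x,\varphi)\mapsto(x-x_*(p),\,\varphi-x_*'(p)(y-y_*(p)))$.

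Let $[p_1,p_2]$ be the middle third of $[p_-,p_+]$.

**Proposition 1.** *Suppose that $h+\varepsilon_*f_*$ has an $\eta$-channel, with $\eta$ small in terms of $\mathcal M$. Then there are a neighborhood $\mathcal O$ of $(f_*,\varepsilon_*)$ and a shy set $\mathcal N$ such that, for all $(f,\varepsilon)\in\mathcal O$ with $f\notin\mathcal N$, some solution of $h+\varepsilon f$ goes from $p=p_1$ to $p=p_2$ near the channel.*

Since $\mathcal A\times\mathbb R$ is separable, countably many such neighborhoods cover any set of pairs $(f,\varepsilon)$ that have channels. So, to prove that almost every $f$ is diffusive, it is enough to construct channels for all small $\varepsilon$ along which the original actions vary by a fixed amount.

### 3.2. Invariant manifolds

Move $p_\pm$ slightly so that $g'(p_\pm)T/L$ is irrational. Multiply $\mathcal R$ by a cutoff in $p$ which is positive exactly on $(p_-,p_+)$ and equals 1 on the middle half. It suffices to prove Proposition 1 for this modified system.

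**Lemma 1.** *Fix $\kappa>0$. For small $\eta$, the cylinder $\{x=0,\ y=y_*(p)\}$ persists as a normally hyperbolic invariant manifold $\Lambda$. Its stable and unstable manifolds $W^s,W^u$ are graphs over $|x|\le3\pi/2$, and are $C^{10}$-close to the unperturbed ones in each chart. They depend on parameters with the same smoothness. Along any orbit segment in $\Lambda$, the tangential derivative and its inverse are at most a constant times the $\kappa$-th power of the normal expansion.*

*Proof.* This is Fenichel's theorem [Fen71]. We explain why it is uniform although the units vary.

In a chart, with time $\nu t$, the unperturbed manifold $y=y_*+\operatorname{sgn}(x)\sqrt{-2V/A}$ over $|x|\le3\pi/2$ is overflowing and exponentially attracting. Backward tangential derivatives grow at most polynomially. These facts hold uniformly in $\mathcal M$ and in $\mu/\ell\le1$.

So for a large fixed rescaled time $\tau_0$, the graph transform sends graphs within $\eta^{1/2}$ of this manifold in $C^{18}$ to graphs within $\eta^{1/2}/C$. It also divides $C^0$ distances by $C$. Here $C$ can be chosen large enough to absorb changes of chart.

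During this time $P$ moves by $O(\eta\tau_0)$. The graph near a given $(p,t)$ is therefore determined by the graph at time $t-\tau_0/\nu(p)$ in a single chart. By induction, the graphs obtained by evolving the unperturbed one from time $-nT$ satisfy the bounds everywhere, and they converge as $n\to\infty$. The limit is $W^u$.

Reversing time gives $W^s$, and $\Lambda=W^s\cap W^u$ near $x=0$. The rates follow by comparison with the model over the time $\tau_0$. Smooth dependence on parameters then follows from the usual theory. ∎

Let $\Lambda_0=\Lambda\cap\{t=0\}$ and let $F$ be the period map. Near $\Lambda_0$ choose coordinates $(\mathsf s,\mathsf u,z)$ such that:

- $W^s=\{\mathsf u=0\}$ and $W^u=\{\mathsf s=0\}$;
- the strong fibers in $W^s$ and $W^u$ are the curves $z=\mathrm{const}$;
- along $\Lambda_0$, the symplectic form is $d\mathsf s\wedge d\mathsf u$ plus the area form of $\Lambda_0$.

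The strong fibers are the characteristic curves of the hypersurfaces $W^s$ and $W^u$.

The upper and lower separatrices cross $\{x=\pi\}$ in two sections $\Sigma_\pm$, with symplectic coordinates $(\varphi,t,p,e)$. There $W^u$ and $W^s$ have equations
$$e+H^u_\pm(\varphi,p,t)=0,\qquad e+H^s_\pm(\varphi,p,t)=0.$$
These four Hamiltonians are $C^2$-close to $g$ in each chart, so they are strictly convex or strictly concave in $p$. Projection along the fibers conjugates their flows to the flow on $\Lambda$, and moves $p$ by less than $\ell$. Thus each $z\in\Lambda_0$ *labels* a stable and an unstable *characteristic* in each section.

A point of $W^u\cap W^s\cap\Sigma_\pm$ is a *transverse* homoclinic point if the stable characteristic through it is transverse to $W^u$. Equivalently, the unstable characteristic is transverse to $W^s$. Such a point defines a local area-preserving map of $\Lambda_0$, the *scattering map*, which sends the unstable label to the stable label.

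Suppose $q_i,q_j$ are transverse homoclinic points with the same stable label $z$. Let $\mathsf s_i^n(z)$ be the $\mathsf s$-coordinate of the orbit of $q_i$ when it lies on the stable fiber of $F^nz$. Set
$$\rho_{ij}(z)=\lim_{n\to\infty}\log|\mathsf s_i^n(z)/\mathsf s_j^n(z)|.$$
This is the logarithm of the ratio of the linearizing coordinates of the two points on the fiber. By the domination in Lemma 1, it extends to a $C^2$ function of nearby labels and of parameters.

### 3.3. Generic conditions

We impose three conditions in the region $p_-<p<p_+$.

**(G1)** No periodic orbit of $F|_{\Lambda_0}$ has multiplier 1. Distinct periodic orbits with the same period and rotation number have distinct actions. The invariant curves of hyperbolic periodic orbits meet transversally.

**(G2)** No characteristic contains three distinct non-transverse homoclinic points.

**(G3)** If $q_0,\dots,q_4$ are distinct transverse homoclinic points with the same stable label $z$, then $d\rho_{10}(z),\dots,d\rho_{40}(z)$ span the cotangent plane.

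**Lemma 2.** *Fix two distinct energies close to that of the channel. For $(f,\varepsilon)$ near $(f_*,\varepsilon_*)$ and $f$ outside a shy set, (G1)–(G3) hold on at least one of the two levels.*

*Proof.* On one level, a failure is described by one of countably many $C^1$ systems with one more equation than unknowns. We check that these systems are submersive under smooth perturbations.

For (G1) this is the Kupka–Smale argument [Rob70]. Any Hamiltonian perturbation of the flow on $\Lambda$ is realized by a function whose differential vanishes on the symplectic normal of $\Lambda$.

A perturbation supported just before the section changes $H^u_\pm$, to first order, by arbitrary germs at finitely many given points. It changes neither $\Lambda$ nor $H^s_\pm$. The same holds with $s$ and $u$ exchanged.

For (G2) there are six equations, namely three intersections and three tangencies. There are five unknowns, namely a label and three times. The germs above control all six equations.

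For (G3) there are four equations $d\rho_{i0}(z)\,\mathbf e=0$. There are three unknowns, namely $z$ and a direction $\mathbf e$. Let $t_i(z)$ be the time at which the stable characteristic meets $W^u$ near $q_i$. The germs allow us to change $dt_i(z)$ arbitrarily while keeping $t_i(z)$ fixed. The linearizing coordinate has non-zero derivative with respect to $t_i$, so $d\rho_{i0}(z)$ changes arbitrarily.

The two levels are disjoint and can be perturbed independently. A failure on both is therefore described by submersive systems with two more equations than unknowns, hence one more after including $\varepsilon$ among the unknowns.

The derivatives of these equations depend continuously on the perturbation in a finite smoothness norm, for which $\mathcal A$ is dense. So submersivity holds locally along a fixed finite-dimensional subspace of $\mathcal A$. On each translate of that subspace, the set of solutions has smaller dimension than the subspace, and its projection has measure zero. ∎

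## 4. Proof of Proposition 1

Assume (G1)–(G3), and suppose that no solution goes from $\{p<p_1\}$ to $\{p>p_2\}$. We shall contradict (G3).

### 4.1. The reachable set

Let $U$ be the open set of points reached in forward time from $\{p<p_1\}$ within the channel. Let $\Omega\subset\Lambda_0$ be the open set of points whose local stable fiber meets $U$, and let $\mathcal K=\overline\Omega$.

The set $\Omega$ is forward invariant. By Poincaré recurrence, $\mathcal K$ is invariant and
$$\Lambda_0\cap\{p<p_1\}\subset\mathcal K\subset\{p\le p_2\}.$$

**Lemma 3.** *Suppose an arc in the unstable manifold of an orbit of $\mathcal K$ has its ends on opposite sides of a local piece of $W^s$. Then it meets that piece at a point whose stable label is in $\mathcal K$. In particular, scattering maps send $\mathcal K$ into $\mathcal K$.*

*Proof.* Let $z\in\Omega$ be recurrent. Then $U$ contains a curve transverse to $W^s$ at a point of the stable fiber of $z$. By the inclination lemma, its iterates accumulate on the unstable fiber of $z$.

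Recurrent points of $\Omega$ are dense in $\mathcal K$, so the given arc is a uniform limit of arcs in $U$. These arcs cross $W^s$ at points with labels in $\Omega$. Pass to the limit. ∎

### 4.2. The highest invariant circle

Take one of the four Hamiltonians $H_\pm^{s,u}$ and identify its annulus with $\Lambda_0$. After changing the signs of $\varphi$ and of the Hamiltonian if necessary, it is convex, and we extend it to a Tonelli Hamiltonian. We use standard Aubry–Mather and weak KAM theory [MF94, Ber08].

For a cohomology class $c\in(p_-,p_+)$, minimizing measures lie in the open annulus, and there is only one of them by (G1). Hence the backward and forward weak KAM solutions $v_c^-$ and $v_c^+$ are unique up to constants and depend continuously on $c$.

We regard them as functions of $(\varphi,t)\in\mathbb R^2$ with mean slope $c$ in $\varphi$, and omit $t$ when $t=0$. Normalize them so that $v_c^-\ge v_c^+$, with equality on the Mather set. After subtracting linear parts, the Peierls barrier from $q$ to $q'$ is $v_c^-(q')-v_c^+(q)$.

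Say that $\mathcal K$ *carries* $c$ if it contains the graph of $\partial_\varphi v_c^-$ at the points of differentiability.

**Lemma 4.** *Let $w$ be semiconcave on a compact interval, with the graph of $w'$ in $\mathcal K$. If $w-v_c^+$ attains its minimum only in the interior, then $\mathcal K$ carries $c$. The conclusion also holds if $w$ is defined on $\mathbb R$ and $w-c\varphi$ is periodic.*

*Proof.* Subtract linear parts, and let $A_c$ be the normalized minimal action on the circle. Put
$$W(\varphi')=\min\{w(\varphi)+A_c(\varphi,0;\varphi',jT):\ \varphi,\ n\le j\le n'\}.$$
As $n\to\infty$ with $n'$ sufficiently large, the minimum of $A_c$ over $j$ converges uniformly to the Peierls barrier. So $W\to v_c^-+\mathrm{const}$, and eventually all minimizers start in the interior.

Their initial momentum is $w'$, so the graph of $W'$ lies in $\mathcal K$. The functions $W$ are uniformly semiconcave, and the inclusion passes to the limit. ∎

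The set of carried classes is non-empty, closed, and bounded away from $p_+$. Let $c_*$ be its maximum.

If $v_{c_*}^--v_{c_*}^+$ were non-constant, apply Lemma 4 to $w=v_{c_*}^-$ on a period between two maxima of this difference. It would show that nearby classes are carried. So $\mathcal K$ contains an invariant Lipschitz graph $\gamma$ of class $c_*$.

By Birkhoff's theorem, an essential invariant circle is a graph for each of the four Hamiltonians. Hence $c_*$ and $\gamma$ are the same for all four, and for the reversed direction of time.

The rotation number of $\gamma$ is irrational. Otherwise its periodic points would be minimizing, hence hyperbolic by (G1), and $\gamma$ would consist of coinciding separatrices. Let $\mathfrak m$ be the unique invariant probability measure on $\gamma$.

**Lemma 5.** *Let $J_0$ be an interval with $\mathfrak m(J_0)>0$. There is $\epsilon_1>0$ such that no Lipschitz graph $w'$ in $\mathcal K$, over an interval $J\supset J_0$, satisfies $0<\int_J(w'-\gamma)<\epsilon_1$.*

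*Proof.* Choose $c_1>c_*$ close to $c_*$. For $c\in(c_*,c_1]$, Mather orbits follow orbits of $\gamma$ for a long time. So some Mather orbit has two points $\varphi_1<\varphi_2$ in the interior of $J_0$, modulo $L$.

The graph of $\partial_\varphi v_{c_1}^+$ lies strictly above $\gamma$, because its orbits have a larger rotation number. Let $\epsilon_1=\int_{J_0}(\partial_\varphi v_{c_1}^+-\gamma)$.

Suppose the stated inequality holds. By continuity there is $c\in(c_*,c_1)$ such that, after adding a constant to $w$, we have $w=v_c^+$ at both ends of $J$. We show that $\mathcal K$ carries $c$ in one of the two directions of time, which is a contradiction.

If $w<v_c^+$ somewhere, Lemma 4 applies. If $w>v_c^+$ at a Mather point, then $w-v_c^-$ is positive there and non-positive at the ends. The time-reversed Lemma 4 then applies.

In the remaining case, $w\ge v_c^+$ with equality at all Mather points of $J$. Let $w_j$ be the Lax–Oleinik image of $w|_J$ after $j$ periods, on the line. Then $w_j\ge v_c^+(\cdot,jT)$, with equality at the images of those Mather points. At these points $w_j$ is therefore differentiable and tangent to $v_c^+$.

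Minimizers cannot cross. So those ending between the images of $\varphi_1$ and $\varphi_2$ start in $[\varphi_1,\varphi_2]$, and the graph of $w_j'$ over that image interval lies in $\mathcal K$.

Since $\varphi_1,\varphi_2$ lie on one orbit, these intervals cover the circle. Pasting the functions $w_j$ at Mather points gives a semiconcave function of class $c$ whose derivative has its graph in $\mathcal K$. Apply Lemma 4. ∎

**Lemma 6.** *At $\mathfrak m$-almost every point, all limits of chords of $\gamma$ have the same direction.*

*Proof.* The smallest and largest limiting slopes $\sigma^-\le\sigma^+$ define invariant line fields. By the linearized equation, their Lyapunov exponents differ by the mean of $H_{pp}(\sigma^+-\sigma^-)$.

Arnaud and Berger [AB16] proved that an ergodic hyperbolic measure of a $C^2$ surface diffeomorphism, if supported on an invariant Jordan curve, is supported on a periodic orbit. Hence both exponents vanish, and $\sigma^+=\sigma^-$ almost everywhere. ∎

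### 4.3. Homoclinic orbits from the circle to itself

**Lemma 7.** *There is a point $z_*\in\operatorname{supp}\mathfrak m$ satisfying Lemma 6 with the following property. In each section, its stable characteristic contains infinitely many transverse homoclinic points whose scattering map sends an arc of $\gamma$ onto a neighborhood of $z_*$ in $\gamma$.*

*Proof.* Fix a section. The unstable and stable characteristics labelled by $\gamma$ form two Lagrangian tori. They are the graphs of $dS^u$ and $dS^s$, where $S^u,S^s$ are $C^{1,1}$ functions on $\mathbb R^2$.

By Stokes' theorem, both tori have the same periods as the invariant torus in $\Lambda$. So $S^u-S^s$ is periodic. Let $Z\subset\mathbb R^2$ be its set of minima. Each point of $Z$ gives a homoclinic point with both labels in $\gamma$.

*Step 1: $Z$ has no compact component.* Otherwise there is a compact set $N$ which meets $Z$ and whose boundary does not. Work with $H^s$, so that $v_{c_*}^+=S^s$. For $c$ slightly larger than $c_*$, the function $S^u-v_c^+$ attains its minimum on $N$ only in the interior.

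Repeat the proof of Lemma 4 with $w=S^u$, allowing the starting point to be anywhere in $N$. At a minimizing starting point $q$, the momentum is $\partial_\varphi S^u$, and the function
$$\Xi=\partial_tS^u+H^s(\varphi,\partial_\varphi S^u,t)$$
vanishes. Thus $q$ is a homoclinic point.

We claim that $\Xi$ takes both signs in every neighborhood of $q$. If $\Xi\le0$ near $q$, starting later on the same extremal costs no more. If $\Xi\ge0$ near $q$, extend the extremal backward along $\dot\varphi=\partial_pH^s(\varphi,\partial_\varphi S^u,t)$; this also costs no more. In either case a whole segment of an extremal consists of minimizing starting points, hence of homoclinic points. This contradicts (G2).

Now foliate a small neighborhood of $q$ by segments of unstable characteristics. By (G2), $\Xi$ vanishes identically on none of them. By connectedness, it takes both signs on one of them. Lemma 3 and the closedness of $\mathcal K$ show that the stable label of $q$ lies in $\mathcal K$. So $\mathcal K$ carries $c$, a contradiction.

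*Step 2.* Let $\xi:\mathbb R^2\to\mathbb R$ be the lifted semiconjugacy to a rotation, chosen constant along stable characteristics. Its level sets are lifted characteristics, or strips of uniformly bounded area.

By Step 1, $Z$ contains continua of arbitrarily large diameter. Suppose $\xi$ were constant on all of them. They would then cross arbitrarily thin strips during a unit time. In the limit, $Z$ would contain a segment of a stable characteristic, contrary to (G2).

So $Z$ contains a compact continuum $C$ on which $\xi$ is not constant. Since the rotation number is irrational, every stable characteristic labelled by $\gamma$ has infinitely many lifts meeting $C$. As $C$ is compact, they give infinitely many distinct homoclinic points. All but two of these are transverse.

Near a transverse point, the homoclinic points with stable label in $\gamma$ form an arc. The continuum $C$ contains a non-trivial subarc through that point. Hence, with countably many exceptions, $C$ contains a two-sided neighborhood of the point in the arc.

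The measure $\mathfrak m$ has no atoms. We can therefore choose $z_*$ outside the exceptional orbits for both sections. ∎

### 4.4. Two consecutive loops

Fix a section and one of the scattering maps $S$ given by Lemma 7. If $S$ preserves the two sides of $\gamma$, put $\Theta=S$. If it exchanges them, put $\Theta=SF^jS$. A suitable $j$ exists because the orbit of $S^{-1}z_*$ accumulates on $z_*$.

In both cases, $\Theta$ sends an arc of $\gamma$ onto a neighborhood of $z_*$ in $\gamma$, preserves its sides, and maps $\mathcal K$ into $\mathcal K$. Its first homoclinic excursion passes through the chosen section.

Fix a small neighborhood $O$ of $z_*$ and a sufficiently short arc $J\subset\gamma$ around $\Theta^{-1}z_*$. Then $F^{-2n}J\subset O$ for infinitely many $n$. Take such an $n$ and write $J_n=F^{-n}J$.

By unique ergodicity, the normal expansion over $n$ iterates on $\gamma$ is $\delta^{-1+o(1)}$, where $\delta=e^{-\lambda_0n}$ and $\lambda_0>0$. Below, $C$ denotes absolute constants, and $\kappa$ in Lemma 1 is chosen so that $C\kappa<1/10$.

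Let $q_i$ be any homoclinic point from Lemma 7, in either section. Continue it over $F^{-2n}J$ and follow it forward for $n$ periods. The piece of $W^u$ through it becomes a graph
$$\mathcal U=\{\mathsf s=\mathsf s_i(\mathsf u,z)\}.$$
Follow the first homoclinic excursion of $\Theta$ backward for $n$ periods. The piece of $W^s$ through it becomes a graph
$$\mathcal S=\{\mathsf u=\mathsf u_0(\mathsf s,z)\}.$$
Both graphs are defined over a $\delta^{1/2}$-neighborhood of $J_n$. Transversality and the graph transform give
$$\|\mathsf s_i\|_{C^2},\ \|\mathsf u_0\|_{C^2}\le\delta^{1-C\kappa},\qquad|\mathsf s_i(0,z)|,\ |\mathsf u_0(0,z)|\ge\delta^{1+C\kappa}\quad(z\in J_n).$$

Define a local map $\Psi$ of $\Lambda_0$ by following four characteristic curves from $z$:

1. the stable fiber, until it meets $\mathcal U$;
2. the characteristic of $\mathcal U$, until it meets $\mathcal S$;
3. the characteristic of $\mathcal S$, until it meets $\{\mathsf s=0\}$;
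4. the unstable fiber, back to $\Lambda_0$.

The characteristic fields of $\mathcal U$ and $\mathcal S$ are within $\delta^{1-C\kappa}$ of $\partial_{\mathsf u}$ and $\partial_{\mathsf s}$ in $C^1$. They are followed for a length at most $\delta^{1-C\kappa}$. Hence
$$\|\Psi-\mathrm{Id}\|_{C^1}\le\delta^{2-C\kappa}.$$

For $z\in J_n$, the second curve belongs to the unstable manifold of an orbit of $\gamma$, and it crosses $\mathcal S$ transversally. Lemma 3 gives
$$\Theta F^n\Psi(J_n)\subset\mathcal K.\tag{1}$$

We now compute the signed area between $\Psi(J_n)$ and $\gamma$. Let $\vartheta$ be a local primitive of the symplectic form which restricts to $p\,d\varphi$ on $\Lambda_0$. Since $\Psi$ is a composition of characteristic holonomies, $\Psi^*\vartheta-\vartheta$ is the differential of the integral of $\vartheta$ along the four curves.

Close this path by a short segment in $\Lambda_0$. The resulting loop is within $\delta^{2-C\kappa}$ of a rectangle with sides $\mathsf s_i(0,z)$ and $\mathsf u_0(0,z)$. So the signed area in question is
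$$\varsigma\,[\mathsf s_i\mathsf u_0]+O(\delta^{3-C\kappa}),$$
where $\varsigma=\pm1$ is a fixed sign, and brackets denote the increment from the left end of $J_n$ to the right end.

The map $\Theta F^n$ preserves area, $\gamma$ and its sides, and its first two derivatives are at most $\delta^{-C\kappa}$. The arc in (1) is therefore a $C^1$-small deformation of $\Theta(J)$, hence a Lipschitz graph. It encloses the same signed area with $\gamma$, up to $O(\delta^{4-C\kappa})$. Since $\Theta(J)$ is a neighborhood of $z_*$ in $\gamma$, it has positive measure. Lemma 5 gives
$$\varsigma\,[\mathsf s_i\mathsf u_0]\le\delta^{3-C\kappa}.\tag{2}$$

Take $q_i\in\Sigma_+$ and $q_0\in\Sigma_-$. The two loops arrive from opposite sides of $\Lambda$, so $\mathsf s_i$ and $\mathsf s_0$ have opposite signs. Apply (2) to both, divide by $|\mathsf s_i\mathsf u_0|$ and $|\mathsf s_0\mathsf u_0|$ respectively, and take logarithms. The factor $\mathsf u_0$ cancels on adding the two inequalities:
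$$\operatorname{sgn}(\varsigma\mathsf s_i\mathsf u_0)\,\big[\log|\mathsf s_i/\mathsf s_0|\big]\le\delta^{1-C\kappa}.$$

Up to another error $\delta^{1-C\kappa}$, the bracket is the increment of $\rho_{i0}$ along $F^{-2n}J$. The ends of this arc are at least $\delta^{C\kappa}$ apart. Let $n\to\infty$, and then shrink $O$ to $z_*$. With $\mathbf e$ the limiting chord direction of Lemma 6, we obtain
$$\operatorname{sgn}(\varsigma\mathsf s_i\mathsf u_0)\,d\rho_{i0}(z_*)\,\mathbf e\le0.$$

Choosing the other section for $\Theta$ reverses the sign of $\mathsf u_0$. Thus $d\rho_{i0}(z_*)\mathbf e=0$ for every $q_i\in\Sigma_+$ given by Lemma 7. This contradicts (G3). Together with Lemma 2, it proves Proposition 1. ∎

## 5. Normal forms

Let $h$ be as in Theorem 2. Fix $I_0\in B'$ with $\nabla h(I_0)\ne0$, and rescale $\alpha$ so that $\alpha=\nabla h(I_0)$. Let $\bar f$ be the mean of $f$ over the angles, and let $\bar f_0$ be its restriction to the plane $I_0+\alpha^\perp$. We assume:

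**(N)** The Hessian of $\bar f_0$ at $I_0$ is non-degenerate, and the third derivative does not vanish on its isotropic lines.

This condition is prevalent. Under it, $\nabla\bar f_0$ is a diffeomorphism from a neighborhood of $I_0$ onto a neighborhood of a closed disc $D\subset\alpha^\perp$. We choose $D$ from a countable family, so it suffices to treat a fixed $D$.

Along a curve $\{v\cdot\nabla\bar f_0=\mathrm{const}\}$, the zeros of $\nabla^2\bar f_0(v,v)$ are simple, because the curve is tangent to $v$ at such a zero. By compactness, every arc of a given length on such a curve contains a subarc on which
$$|\nabla^2\bar f_0(v,v)|\ge c|v|^2.\tag{3}$$
The length of the subarc and the constant are uniform in $v$.

In this section and the next, $c$ and $C$ are positive constants independent of $\varepsilon$, and $o(\cdot)$ refers to $\varepsilon\to0$.

### 5.1. Choice of the resonance

For $k\in\mathbb R^3$ and $w\in D$, put
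$$L_k(w)=\frac{k\cdot\alpha}{\varepsilon}+k\cdot w,\qquad\langle k\rangle=|k|+\frac{|k\cdot\alpha|}{\varepsilon}.$$
Then $\langle k\rangle\asymp|k|+|L_k(w)|$.

Let $\lambda_1\le\lambda_2$ be the first two successive minima of $\mathbb Z^3$ for the norm $\langle\cdot\rangle$, and let $k'$ realize $\lambda_1$. Minkowski's theorem gives $\lambda_2\le C\varepsilon^{-1/2}$. Hence $k'\cdot\alpha\to0$, and $|k'|\to\infty$ because $\alpha$ is non-resonant.

**Lemma 8.** *For small $\varepsilon$, there are a primitive vector $k_*$ of length $K$, a zero $w_*\in\frac12D$ of $L_{k_*}$, and a number $m\le K$, with the following properties.*

*(a) $|L_k(w_*)|\ge c\langle k\rangle$ for $0<|k|\le0.9K$.*

*(b) Suppose $|w-w_*|\le c$ and $|L_{k_*}(w)|\le1$. Then at most $C$ integer vectors $k\notin\mathbb Zk_*$ satisfy $|k|\le3K$ and $|L_k(w)|\le1$. Each of them has $|k|\ge K+m$.*

*(c) $m\to\infty$, $\varepsilon K\to0$, $K\ge c\lambda_1$, and $K/\lambda_1=o(m)$.*

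*Proof.* Let $C_0$ be a large constant. The constants in Cases B and C do not depend on it.

*Case A: $\lambda_2\le C_0\lambda_1$.* Let $w_0$ be the center of $D$. Apply Minkowski's theorem to the sublattice spanned by the first two minima. For large fixed $R$, it gives a non-zero $k$ with $\langle k\rangle\le R\lambda_2$ and $|L_k(w_0)|\le C\lambda_2/R$. The zero line of $L_k$ then passes close to $w_0$. Let $k_*$ be the corresponding primitive vector.

Only boundedly many integer vectors have $\langle k\rangle\le CK$. For each of these outside $\mathbb Zk_*$, the restriction of $L_k$ to the line is an affine function of size at least $c\lambda_1$. Choose $w_*$ on the line away from their zeros.

Then $|L_k|\ge c\langle k\rangle$ near $w_*$ for all $k\notin\mathbb Zk_*$ with $|k|\le3K$. Take $m=K$.

*Case B: $\lambda_2>C_0\lambda_1$, and $L_{k'}$ vanishes in $\frac12D$.* Take $k_*=k'$ and $m=K$. Every vector not parallel to $k'$ has $\langle k\rangle\ge C_0K$, which gives the same estimate.

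*Case C: $\lambda_2>C_0\lambda_1$, and $L_{k'}$ does not vanish in $\frac12D$.* Then $|L_{k'}|\asymp\lambda_1$ on $\frac14D$. For $w$ in this disc, define
$$\pi_wk=k-\frac{L_k(w)}{L_{k'}(w)}\,k'.$$
This map embeds $\mathbb Z^3/\mathbb Zk'$ as a lattice in a plane close to $\alpha^\perp$. Also $|\pi_wk|$ is comparable to the $\langle\cdot\rangle$-distance from $k$ to $\mathbb Rk'$.

The shortest vector of this lattice therefore has length $\asymp\lambda_2$. Boundedly many classes have length at most $C\lambda_2$, and the angle between any two non-parallel ones is bounded below.

Differentiation gives
$$d|\pi_wk|=-\frac{k'\cdot\pi_wk}{|\pi_wk|}\,\frac{\pi_wk\cdot dw}{L_{k'}(w)}.$$
Put $m_0=|k'|\lambda_2/\lambda_1$. The vector $k'$ is almost contained in $\alpha^\perp$, so it cannot be almost orthogonal to two directions of that plane which make a definite angle. Consequently, for two non-parallel short classes, the difference of their lengths has gradient of size at least $cm_0$. Its first and second derivatives are at most $Cm_0$.

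It follows that on some disc of fixed radius, one primitive class is shorter than every non-parallel class by at least $cm_0$. Choose a representative $k_*$ with $|L_{k_*}|\le C\lambda_1$ at the center of that disc. Then $K\asymp\lambda_2$, and the zero line of $L_{k_*}$ passes within $C/C_0$ of the center. Take $w_*$ on it near the center, and let $m$ be a small constant multiple of $m_0$.

If $|L_k(w)|\le1$, then $|k-\pi_wk|\le C$, and $k$ is the only such representative of its class. This proves (b).

For (a), multiples of $k'$ satisfy the estimate. Any other $k$ has $|\pi_{w_*}k|\ge K$. So $|k|\le0.9K$ forces $|L_k(w_*)|\ge cK$, and hence $|L_k(w_*)|\ge c\langle k\rangle$.

Finally, $K/\lambda_1\le Cm/|k'|$ in Case C, while $K/\lambda_1$ is bounded in the other cases. This gives (c). ∎

Round $m$ and $\lambda=\lambda_1$ down to powers of 2. Approximate $w_*$ by a point of a fixed, sufficiently fine, finite net. The *type* of $\varepsilon$ consists of $k_*$, $\lambda$, $m$ and this point. In Case C with $|k'\cdot\alpha|\ge\varepsilon|k'|$, we also include $k'$.

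On each type, use the distance
$$\mathfrak d(\varepsilon,\varepsilon')=|\varepsilon-\varepsilon'|+\max_{0<|k|\le K}\max(|k|,\lambda)\left|\langle k\rangle_\varepsilon^{-1}-\langle k\rangle_{\varepsilon'}^{-1}\right|.$$

**Lemma 9.** *There are at most $m^C$ types with a given $m$. For $0<\epsilon<1$, each of them is covered by $m^C/\epsilon$ sets of $\mathfrak d$-diameter $\epsilon$.*

*Proof.* If $k'$ is not part of the type, then $m\asymp K$ and $\lambda\le CK$. This bounds the number of types. Each of the $O(K^3)$ functions $\max(|k|,\lambda)/\langle k\rangle_\varepsilon$ is monotone in $\varepsilon$ and bounded by 1 on the type. This gives the covering.

Otherwise $|k'|\le Cm$ and $\lambda_1\asymp|k'\cdot\alpha|/\varepsilon$. Projection along $k'$ onto $\alpha^\perp$ is then bounded for $\langle\cdot\rangle$. So $\lambda_2$ is comparable to the length of the shortest non-zero vector in the projected lattice, which depends only on $k'$.

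Since $m\asymp|k'|\lambda_2/\lambda_1$, the pair $(k',m)$ determines $\varepsilon$ up to a bounded factor. There are then $O(1)$ choices of $\lambda$ and $O(\lambda_2/\lambda_1)=O(m)$ choices of $k_*$. The covering follows from $\mathfrak d\le C|\log(\varepsilon/\varepsilon')|$. ∎

### 5.2. Elimination of the low harmonics

Let $f$ range over a compact subset of $\mathcal A$ with fixed mean. We work on a complex ball of small fixed radius, centered at the point of $I_0+\alpha^\perp$ that corresponds to the chosen net point. The norm $\|\cdot\|$ is now taken over this ball, still with the full width $s$.

**Proposition 2.** *For small $\varepsilon$ there is a real-analytic function $S(\theta,J)$ such that*
$$H(\theta,J+\partial_\theta S)=N(J)+\varepsilon P(\theta,J),$$
*where $P$ has only harmonics $|k|>0.9K$, and*
$$\|P\|\le C,\qquad\|S\|\le C/\lambda,\qquad\|\partial_\theta S\|=o(1),\qquad N=h+\varepsilon(\bar f+o(1)).$$
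*On each type, $P$, $\lambda S$, $\partial_\theta S$ and $(N-h)/\varepsilon$ are uniformly Lipschitz in $\varepsilon$ for $\mathfrak d$.*

*Suppose we add to $f$, staying in the compact set, a function $G$ whose harmonics satisfy $|k|\ge K-o(K)$. Then, for real $\theta$ and up to errors $O(e^{-1.05sK})$, the functions $S$, $\partial_\theta S$ and $(N-h)/\varepsilon$ are unchanged, and $P$ changes by $G(\theta,J+\partial_\theta S)$.*

*Proof.* Let $\Pi$ be the projection on the harmonics $0<|k|\le0.9K$. By Lemma 8(a), for these harmonics the divisors
$$d_k(J)=k\cdot(\nabla h(J)/\varepsilon+\nabla\bar f(J))$$
satisfy $|d_k|\ge c\langle k\rangle$ on the ball.

Write $S_k=v_k/(id_k)$ and $\partial_\theta S=\mathcal Dv$. The operator $\mathcal D$ has multiplier $k/d_k$, so it is bounded. The equation $\Pi H(\theta,J+\partial_\theta S)=0$ becomes
$$(1+\mathcal B)v+\Pi f+\Pi Q(\mathcal Dv)+\varepsilon\Pi Q_1(v)=0,\qquad\mathcal B=\Pi\,\partial_I(f-\bar f)\cdot\mathcal D.\tag{4}$$
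Here $Q$ is the quadratic Taylor remainder of $f$. The last term is the remainder of $h$. It has the stated size because $h$ depends only on $\alpha\cdot I$, and $\alpha\cdot\mathcal Dv=O(\varepsilon\|v\|)$.

For a fixed $j\ne0$, one of $\langle k\rangle$ and $\langle k+j\rangle$ is at least $|j\cdot\alpha|/2\varepsilon$. Therefore
$$\|\mathcal D\,\Pi\,e^{ij\cdot\theta}\mathcal D\|\le C\varepsilon K/|j\cdot\alpha|\to0.$$
Approximating $f$ by trigonometric polynomials gives $\|\mathcal D\mathcal B\|\to0$ and $\|\mathcal D\Pi f\|\to0$, uniformly on the compact set. In particular $\|\mathcal B^2\|\to0$, so $1+\mathcal B$ has a uniformly bounded inverse.

The vector $v_0=-(1+\mathcal B)^{-1}\Pi f$ is bounded, and $\mathcal Dv_0=o(1)$. The contraction principle solves (4) with $v=v_0+o(1)$. Since $|d_k|\ge c\lambda$, the stated bounds follow.

For two parameters of the same type,
$$|d_k^{-1}-d_k'^{-1}|\le C\left|\langle k\rangle_\varepsilon^{-1}-\langle k\rangle_{\varepsilon'}^{-1}\right|.$$
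This gives the Lipschitz assertion.

All the operator estimates also hold for the Fourier norm of width zero. In that norm,
$$\Pi G(\theta,J+\mathcal Dv)=O(e^{-1.1sK+o(K)}).$$
Indeed, a harmonic $k$ of $G$ must be combined with a harmonic of order at least $|k|-0.9K$ to contribute. Subtracting the two equations (4) proves the last assertion. ∎

Let $\psi=\theta+\partial_JS$. In the symplectic coordinates $(\psi,J)$, the Hamiltonian is $N+\varepsilon\sum_ka_k(J)e^{ik\cdot\psi}$, where
$$a_k(J)=\int P(\theta,J)\,e^{-ik\cdot(\theta+\partial_JS)}\det(1+\partial_\theta\partial_JS)\,\frac{d\theta}{(2\pi)^3}.\tag{5}$$
The Fourier norm is submultiplicative. So, on a slightly smaller ball,
$$|a_k|\le Ce^{-s|k|+C|k|/\lambda},\qquad\text{and also}\qquad|a_k|\le e^{-0.89sK}\ \text{ for }|k|\le3K.\tag{6}$$

Write $a=a_{k_*}$. By Lemma 8(c), the function $a$ and its derivatives in $J$ are bounded by $e^{-sK+o(m)}$. So is its Lipschitz constant for $\mathfrak d$.

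Let $\Gamma$ be the real curve $\{N=h(I_0),\ k_*\cdot\nabla N=0\}$ in the ball. Its length is bounded below, and on each type it depends on $\varepsilon$ in a Lipschitz way for $\mathfrak d$.

## 6. Proof of Theorem 2

### 6.1. A lower bound on the amplitude

To each type associate the window
$$\mathcal W=\{k\in\mathbb Z^3:|k-k_*|\le\sqrt{mK/\lambda}\}.$$
Its radius is $o(m)$, but much larger than $K/\lambda$.

Let $b_k$ be the sum of $m^{-C_1}$ over the types whose window contains $k$. By Lemma 9, $\sum_kb_k<\infty$ if $C_1$ is large. Consider the random function
$$\operatorname{Re}\sum_kb_ke^{-s|k|}q_k(I)e^{ik\cdot\theta}.$$
Each $q_k$ is a complex affine function, and the real and imaginary parts of all coefficients are independent and uniform in $[-1,1]$.

This function has zero mean over the angles, and its law has compact support in $\mathcal A$. Add it to any fixed function satisfying (N) with the disc $D$, and call the sum $f$.

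**Lemma 10.** *Almost surely, for every small $\varepsilon$, the curve $\Gamma$ contains an arc of length at least $c$ on which*
$$|a|\ge e^{-sK-sm/100}.\tag{7}$$

*Proof.* Put $\epsilon=e^{-sm/100}$. Fix a type, and condition on all coefficients outside its window.

First fix $\varepsilon$ and two real points $J_1,J_2$ at distance at least $c$. By Proposition 2 and (5), the pair $(a(J_1),a(J_2))\in\mathbb C^2$ is a real-affine function of the remaining coefficients, up to an error $O(e^{-1.04sK})$. This error is much smaller than $\epsilon e^{-sK}$.

Omit the weights $b_ke^{-s|k|}$ for a moment. Up to an operator of norm $o(1)$ on $\ell^2$, the linear part of this function is
$$(q_k)\longmapsto\left(\frac12\sum_{k\in\mathcal W}q_k(J_l)\int e^{i(k-k_*)\cdot\theta}E_l(\theta)\frac{d\theta}{(2\pi)^3}\right)_{l=1,2},\qquad E_l=e^{-ik_*\cdot\partial_JS(\theta,J_l)}.$$

We have $|E_l|=1$ and $|\partial_\theta E_l|\le CK/\lambda$. By Parseval's identity, the Fourier coefficients of $E_l$ appearing in the sum have $\ell^2$ norm $1-o(1)$. The same bound shows that the complex conjugate terms, which were omitted, contribute $o(1)$.

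The values $q_k(J_1)$ and $q_k(J_2)$ can be prescribed independently. Hence the four real singular values of the map are bounded below.

Now restore the weights. They are at least $e^{-sK-o(m)}$, and there are $O(m^3)$ variables. So some $4\times4$ minor is at least $e^{-4sK-o(m)}$. Consequently,
$$\mathbb P\left(|a(J_1)|,|a(J_2)|\le e^{o(m)}\epsilon e^{-sK}\right)\le\epsilon^4e^{o(m)}.$$

Next let $\varepsilon$ and the two points of $\Gamma$ vary. The coefficients in the window move $\Gamma$ by a negligible amount. By Lemma 9, a deterministic net of $m^C\epsilon^{-3}$ triples approximates all possible triples within $\epsilon$.

By the Lipschitz bounds, the probability that (7) fails at two points of $\Gamma$ at distance at least $c$, for some $\varepsilon$ of the given type, is therefore at most $\epsilon e^{o(m)}$. These probabilities are summable over the types.

By the Borel–Cantelli lemma, almost surely only finitely many types are exceptional. Since $m\to\infty$ as $\varepsilon\to0$, for all small $\varepsilon$ the points of $\Gamma$ violating (7) form a set of diameter at most $c$. Choose $c$ small compared with the length of $\Gamma$. ∎

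### 6.2. Construction of the channel

Shorten the arc of Lemma 10 so that (3) also holds for the direction of $k_*$. Absorb $\varepsilon a_0$ into $N$; this moves the arc by a negligible amount. Put $\tilde d_k=k\cdot\nabla N/\varepsilon$.

Let $\zeta$ be a smooth even function equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Perform one averaging step, generated up to sign by
$$\sum_{0<|k|\le3K}\frac{1-\zeta(e^{sK/10}\tilde d_k)}{i\tilde d_k}\,a_k\,e^{ik\cdot\psi}.$$
By (6), the Hamiltonian becomes
$$N+\varepsilon\sum_{0<|k|\le3K}\zeta(e^{sK/10}\tilde d_k)\,a_ke^{ik\cdot\psi}+O(\varepsilon e^{-1.5sK}).$$
In these estimates, each of the finitely many derivatives we need costs at most $e^{0.11sK}$ in $J$, and $CK$ in $\psi$.

Restrict to a neighborhood of the arc of width $C\sqrt{|a|}\le e^{-0.49sK}$. There the cutoff of $k_*$ equals 1. The higher multiples of $k_*$ are negligible by (6).

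We can write $\nabla N$ as a factor $1+o(1)$ times $\alpha+\varepsilon w$, with $w=\nabla\bar f_0+o(1)\in\alpha^\perp$. Lemma 8(b) then shows that only boundedly many other harmonics remain at each point. By (6) and (7), each has size at most
$$e^{-sK-sm+o(m)}=o(|a|).$$
The Hamiltonian is therefore
$$N(J)+2\varepsilon|a(J)|\cos(k_*\cdot\psi+\arg a(J))+o(\varepsilon|a|).\tag{8}$$
The error estimate remains true with derivatives, if actions are measured in units of $\sqrt{|a|}$ and angles in units of $1/K$. In these units $\log a$ is asymptotically constant on bounded sets, by (7) and the upper bounds following (6).

Use $t=\psi_3$ as time, and solve the energy equation for $J_3$. The integrable part becomes an affine function plus $\varepsilon(\bar f_0/\alpha_3+o(1))$. The quadratic corrections arising from the other terms of (8) are negligible.

Write $k_*=(k_1,k_2,k_3)$, so that $|(k_1,k_2)|\asymp K$. Take
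$$x=k_*\cdot\psi,\qquad\varphi=-k_2\psi_1+k_1\psi_2+\omega_0t,$$
where $\omega_0$ is chosen to make the lattice on $\{x=0\}$ rectangular. Choose $\mu=\ell=\sqrt{|a|}/K$, and $\nu$ such that $\mu\nu=\varepsilon|a|$.

After the normalizations of Section 3.1, the rescaled Hamiltonian is $o(1)$-close to
$$\tfrac12A_1Y^2+A_2(\cos x-1)+\tfrac12A_3P^2.$$
By (N) and (3), the numbers $A_1$, $A_2$ and $|A_3|$ are bounded above and away from zero. These models form a compact family.

We have thus constructed, almost surely and for every small $\varepsilon$, an $o(1)$-channel. The actions vary by a fixed amount across its middle third, and the normalizing transformations change them by $o(1)$.

Apply Proposition 1, and take the countable union of the exceptional sets over the discs $D$ and the rational balls $B'$. This proves Theorem 2. ∎

## 7. Proofs of Theorem 1 and Theorem 3

Fix a ball $B'$, and suppose that $h$ is not as in Theorem 2. We find an open prevalent set of $f$ on which one of two things holds for all small $\varepsilon$, with locally uniform constants: there is a drift of fixed size, or there is a channel of fixed length.

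If $h$ is constant, the drift exists as soon as $f$ depends on the angles in $B'$. Otherwise shrink $B'$ so that $\nabla h\ne0$, and consider the maximal rank of the second fundamental form of the level sets of $h$.

Whenever $\partial_3h\ne0$, we use $t=\theta_3$ as time. On a fixed energy level this gives a Hamiltonian
$$h_*+\varepsilon f_*+O(\varepsilon^2),$$
where $h_*$ describes the level set of $h$ as a graph, and $f_*$ is the restriction of $f/\partial_3h$ to it.

### 7.1. Plane level sets

Suppose the rank is zero, so that the level sets are planes. Their normal direction cannot be constant and non-resonant, since $h$ is not as in Theorem 2. A non-constant continuous curve of directions contains a resonant one. So one of the planes has a resonant normal.

On that plane $h_*$ is affine, with gradient $\omega$ such that $k\cdot(\omega,1)=0$ for some $k\in\mathbb Z^3\setminus\{0\}$. Pass to the angles $(\theta_1,\theta_2)-\omega t$. By the averaging theorem, on times of order $1/\varepsilon$ the solutions follow those of the resonant part of $\varepsilon f_*$.

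If $f_k\ne0$ at a fixed point of the plane, this resonant part has a solution with non-constant actions. This gives the drift, as in [Bou15].

### 7.2. Curved level sets

Suppose the rank is positive, and take a point where it is maximal. There is a vector $v$ with $v\cdot\nabla h=0$ and $\nabla^2h(v,v)\ne0$ at this point. Approximating $v$ by a rational direction and moving the point slightly, we may replace $v$ by a primitive integer vector.

After an integer change of coordinates, this vector is $(1,0,0)$, and
$$h_*(y,p)=g_0(p)+\tfrac12A(p)(y-y_*(p))^2+O(|y-y_*|^3),\qquad g_0''=\det\nabla^2h_*/A.$$
We may assume $A>0$.

If the rank is two, then $g_0''\ne0$, and we choose a base point $p_0$ where $g_0'$ is irrational.

If the rank is one, $\nabla h_*$ is constant on the resonant curve, and its image near that curve is one-dimensional. The range of the Hessian is therefore constant along the resonant curve, and so is its kernel, which is tangent to that curve. Hence $g_0$ and $y_*$ are affine.

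**Irrational $g_0'(p_0)$.** Let $V_0(x,p)$ be the mean of $f_*$ over $(\varphi,t)$ at $y=y_*(p)$. Assume that $V_0(\cdot,p_0)$ has a unique, non-degenerate maximum, and let $M(p)=\max_xV_0(x,p)$. In rank one, assume also that $M''(p_0)\ne0$.

These conditions are open and prevalent. This follows by adding to $V_0$ multiples of $\cos x$, $\sin x$ and $(p-p_0)^2$.

Given $\eta$, truncate $f_*$ so that its tail is much smaller than $\eta$ in $C^{20}$. The remaining harmonics that depend on $(\varphi,t)$ are non-resonant near a fixed segment of the resonant curve. In rank two, this segment is chosen after the truncation. In rank one, the frequency is constant, so the segment can be chosen first.

One averaging step removes these harmonics. On $|y-y_*|\le C\sqrt\varepsilon$, the Hamiltonian becomes
$$g_0(p)+\tfrac12A(p)(y-y_*)^2+\varepsilon V_0(x,p)+\mathcal R,$$
where $\mathcal R/\varepsilon$ is as small as required in the charts below. Take $g=g_0+\varepsilon M$ and $\mu=\nu=\sqrt\varepsilon$.

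- In rank two, take $\ell=\sqrt\varepsilon$. The models are $\frac12A(p)Y^2+V_0(x,p)+\frac12g_0''(p)P^2$, with $p$ frozen.
- In rank one, take $\ell$ small and fixed. The models are $\frac12A(p+\ell P)Y^2+V_0(x,p+\ell P)$, and the twist comes from $M''\ne0$.

In both cases we obtain an $\eta$-channel of fixed length.

**Rank one and rational $g_0'$.** Put $\tilde y=y-y_*(p)$ and $\phi=\varphi+y_*'x-g_0't$. The system remains periodic in $t$, and one averaging step over that period gives
$$\bar H+\varepsilon\tilde yR_1+\varepsilon^2R_2,\qquad\bar H=\tfrac12A(p)\tilde y^2+O(\tilde y^3)+\varepsilon V_1(x,\phi,\tilde y,p).$$
Here $R_1,R_2$ are bounded together with their derivatives.

The function $V_1(\cdot,\cdot,0,p_0)$ is defined on a two-dimensional torus. For an open prevalent set of $f$, it has a non-degenerate minimum. Near this minimum there is a point where
$$\partial_xV_1=0,\qquad\partial_x^2V_1>0,\qquad\partial_\phi V_1\ne0.$$
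Start there with $\tilde y=0$. As long as $|\tilde y|\le\sqrt\varepsilon$,
$$\frac{d\bar H}{dt}=O(\varepsilon^2),\qquad\dot\phi=O(\varepsilon),\qquad\dot p=-\varepsilon\partial_\phi V_1+O(\varepsilon^{3/2}).$$

During a time $c/\varepsilon$, the quantities $\phi$, $p$ and $\bar H/\varepsilon$ change by $O(c)$. The potential well then keeps $x$ and $\tilde y/\sqrt\varepsilon$ within $O(\sqrt c)$ of their initial values. For small fixed $c$, the derivative $\partial_\phi V_1$ stays away from zero, and $p$ drifts by a fixed amount.

### 7.3. Conclusion

Proposition 1 and Theorem 2 now prove Theorem 1.

For Theorem 3, take a neighborhood in $\mathcal A$ on which the constants $\delta_0,\varepsilon_0$ found above are uniform. For each $j$, consider the perturbations in this neighborhood that have a drift larger than $\delta_0$ for every $\varepsilon\in[1/j,\varepsilon_0]$.

This set is open, by compactness of the interval and continuous dependence of solutions. It is dense in the neighborhood, because its complement there is shy. Intersecting over $j$, and then over the rational balls $B'$, proves Theorem 3. ∎

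## References

[AB16] M.-C. Arnaud and P. Berger, *The non-hyperbolicity of irrational invariant curves for twist maps and all that follows*, Rev. Mat. Iberoam. 32 (2016).

[Arn64] V. I. Arnold, *Instability of dynamical systems with several degrees of freedom*, Sov. Math. Doklady 5 (1964).

[Ber08] P. Bernard, *The dynamics of pseudographs in convex Hamiltonian systems*, J. Amer. Math. Soc. 21 (2008).

[BKZ16] P. Bernard, V. Kaloshin and K. Zhang, *Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders*, Acta Math. 217 (2016).

[Bou15] A. Bounemoura, *Generic perturbations of linear integrable Hamiltonian systems*, arXiv:1511.08184.

[Che18] C.-Q. Cheng, *The genericity of Arnold diffusion in nearly integrable Hamiltonian systems*, arXiv:1801.02921.

[CL22] Q. Chen and R. de la Llave, *Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems*, Nonlinearity 35 (2022).

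[CX15] C.-Q. Cheng and J. Xue, *Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom*, arXiv:1503.04153.

[CY04] C.-Q. Cheng and J. Yan, *Existence of diffusion orbits in a priori unstable Hamiltonian systems*, J. Differential Geom. 67 (2004).

[Fen71] N. Fenichel, *Persistence and smoothness of invariant manifolds for flows*, Indiana Univ. Math. J. 21 (1971).

[GLS20] M. Gidea, R. de la Llave and T. M-Seara, *A general mechanism of diffusion in Hamiltonian systems: qualitative results*, Comm. Pure Appl. Math. 73 (2020).

[GT17] V. Gelfreich and D. Turaev, *Arnold diffusion in a priori chaotic symplectic maps*, Comm. Math. Phys. 353 (2017).

[Gul26] A. Gulkanov, *The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom*, arXiv:2612.36634.

[HSY92] B. Hunt, T. Sauer and J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

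[Koc99] H. Koch, *A renormalization group for Hamiltonians, with applications to KAM tori*, Ergodic Theory Dynam. Systems 19 (1999).

[KZ20] V. Kaloshin and K. Zhang, *Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom*, Ann. of Math. Studies 208 (2020).

[LeC07] P. Le Calvez, *Drift orbits for families of twist maps of the annulus*, Ergodic Theory Dynam. Systems 27 (2007).

[MF94] J. Mather and G. Forni, *Action minimizing orbits in Hamiltonian systems*, Lecture Notes in Math. 1589 (1994).

[Moe02] R. Moeckel, *Generic drift on Cantor sets of annuli*, Contemp. Math. 292 (2002).

[Rob70] R. C. Robinson, *Generic properties of conservative systems*, Amer. J. Math. 92 (1970).
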